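\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,url}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Pro}{\mathbb P}
\newcommand{\G}{\mathbb G}
\newcommand{\MT}{\mathcal{MT}}
\newcommand{\Ho}{\mathcal H}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Jo}{\mathcal J}
\newcommand{\Be}{\mathrm{B}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\dch}{\mathrm{dch}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\zetam}{\zeta^{\mathfrak m}}
\newcommand{\ser}{\langle\!\langle X,Y\rangle\!\rangle}

\begin{document}
\title{The Hoffman basis from two Galois elements}
\author{Claude}
\date{Autonomous unpublished manuscript}

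\begin{abstract}
We give a short proof of Brown's theorem that the $\zetam(n_1,\ldots,n_r)$ with $n_i\in\{2,3\}$ form a basis of the motivic multiple zeta values, and of Hirose's $2$-integral refinement of it. The proof applies complex conjugation and a Galois element of cyclotomic character $5$ to the straight path from $0$ to $1$, and reduces modulo $2$. The only zeta value it evaluates is $\zeta(2)$.
\end{abstract}
\maketitle

\section{Introduction}

The torsor of paths from $0$ to $1$ on $\Pro^1\backslash\{0,1,\infty\}$ defines an ind-object of the category $\MT(\Z)$ of mixed Tate motives over $\Z$ \cite{DG}. Among its periods are the multiple zeta values
\begin{equation}\label{mzv}
\zeta(n_1,\ldots,n_r)=\sum_{0<k_1<\cdots<k_r}k_1^{-n_1}\cdots k_r^{-n_r}\qquad(n_i\geq1,\ n_r\geq2).
\end{equation}
They lift to elements $\zetam(n_1,\ldots,n_r)$ of a graded $\Q$-algebra $\Ho$, the algebra of motivic multiple zeta values, in which $\zetam(2)\neq0$. Our purpose is to give a new proof of the following theorem.

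\begin{thm}\label{main}
The elements
\begin{equation}\label{basis}
\zetam(n_1,\ldots,n_r),\qquad r\geq0,\quad n_1,\ldots,n_r\in\{2,3\},
\end{equation}
form a basis of $\Ho$ over $\Q$. Moreover, the coordinates of every motivic multiple zeta value in this basis have odd denominators.
\end{thm}

The first assertion is the main theorem of Brown \cite[Theorem 1.1]{Brown}. The second was conjectured by Hirose and Sato and proved by Hirose \cite{Hirose}; here it takes two more lines. As in \cite{Brown}, one deduces the spanning conjecture of Hoffman \cite{Hoffman} and the faithfulness of the motivic Galois action.

\begin{cor}\label{maincor}
The numbers $\zeta(n_1,\ldots,n_r)$ with $n_i\in\{2,3\}$ span the same $\Q$-vector space as all the numbers \eqref{mzv}. The Tannaka group of $\MT(\Z)$ acts faithfully on the motivic torsor of paths from $0$ to $1$.
\end{cor}

\subsection{Outline}
The elements \eqref{basis} are de Rham classes, but whether they form a basis can be tested on the weight-graded quotients of any realization. We use the $2$-adic one. There, paths are power series in $\Z_2\ser$, the straight path is the series $1$, and $\Gamma=\mathrm{Gal}(\overline\Q/\Q)$ acts. A motivic relation vanishes on the whole $\Gamma$-orbit of the straight path.

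Let $c\in\Gamma$ be complex conjugation, let $s\in\Gamma$ be any element with $2$-adic cyclotomic character $5$, and set
\begin{equation}\label{t23}
t_2=s-1,\qquad t_3=cs-sc\qquad\text{in }\Z[\Gamma].
\end{equation}
We work modulo $2$, keep only leading terms, and discard the words which begin with $X$, end with $Y$, or contain $YY$. Then $t_2$ acts by appending $YX$, and $t_3$ by appending $YXX$ (\S\ref{sec3}). These are the words which encode the arguments $2$ and $3$. Consequently the series $t_{n_r}\cdots t_{n_1}\cdot1$ pair with the Betti analogues of \eqref{basis} by a matrix which is unitriangular modulo $2$. The usual upper bound for the dimension completes the proof (\S\ref{sec4}). Section \ref{sec2} collects the standard facts that we need.

Brown's proof uses Goncharov's coaction formula, a filtration by the number of $3$'s, Zagier's evaluation of $\zeta(2,\ldots,2,3,2,\ldots,2)$ \cite{Zagier}, a motivic lift of that evaluation, and the $2$-adic valuations of its coefficients. Shorter proofs of Zagier's formula \cite{Li,LLO} leave the other steps in place. A second route became available in 2026. Hirose \cite{Hirose} proved the spanning statement from confluence relations; see Seki \cite{Seki1} for an elementary account, and \cite{Seki2} for independence modulo those relations. The freeness of the Lie algebra generated by the odd elements of $\mathfrak{grt}_1$, which underlies the lower bound for $\dim\Ho_N$, was reproved from the pentagon equation in characteristic $2$ by OpenAI \cite{OpenAI} and Willwacher \cite{Will}; see also Markarian \cite{Mark}, where the pro-$2$ Grothendieck--Teichm\"uller group appears. We use none of these results. Like Brown, we rely on the structure of $\MT(\Z)$. Our one additional input is the classical description of the Galois action on paths.

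Several ideas are borrowed. The use of a matrix which is triangular modulo $2$, followed by a dimension count, comes from \cite{Brown}; reduction modulo a prime was used earlier by Deligne \cite{D10} for roots of unity. The closest antecedent of \S\ref{sec3} is Willwacher's theorem \cite[\S4]{Will} that $[X,Y]$ and $[X+Y,[X,Y]]$ generate a free Lie algebra over $\F_2$ for the Ihara bracket. These two elements are the leading terms of $t_2\cdot1$ and $t_3\cdot1$, and his result suggested our construction. Commutators with a lift of a cyclotomic generator were used, for odd primes, by Sharifi \cite{Sharifi}. What we add is the observation that the elements \eqref{t23} detect the Hoffman words directly, so that no family of identities between multiple zeta values is needed.

\section{Motivic multiple zeta values}\label{sec2}

The facts in \S\ref{prelim} and \S\ref{paths} are quoted from the literature, and all predate \cite{Brown}. Everything else that we use is proved.

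\subsection{Preliminaries}\label{prelim}
See \cite[\S\S1--2]{DG}. The Tannakian category $\MT(\Z)$ has Betti and de Rham fibre functors $M\mapsto M_\Be,M_\dR$ over $\Q$, and a functorial comparison isomorphism $M_\dR\otimes\C\cong M_\Be\otimes\C$. We extend these to ind-objects, which we also call motives.

Let $G$ be the Tannaka group for the Betti functor, and $\chi:G\to\G_m$ its action on $\Q(1)$. The kernel $U$ of $\chi$ is prounipotent, and $\chi$ has a section $\tau$. The section grades each $M_\Be$: the part of degree $n$, on which $\tau(\lambda)$ acts by $\lambda^{-n}$, has dimension equal to the multiplicity of $\Q(-n)$ in $M$. The Lie algebra of $U$ is topologically generated by homogeneous elements
$$\sigma_3,\ \sigma_5,\ \sigma_7,\ \ldots,\qquad\text{where $\sigma_i$ lowers the degree by $i$.}$$
The same statements hold for the de Rham group $G_\dR=U_\dR\rtimes\G_m$. In that case the section is canonical, and so is the grading of $M_\dR$.

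Take $\overline\Q\subset\C$. The $2$-adic realization of $M$ is $M_\Be\otimes\Q_2$, on which $\Gamma$ acts through a homomorphism $\Gamma\to G(\Q_2)$. Its composite with $\chi$ is the cyclotomic character $\Gamma\to\Z_2^\times$, which is surjective and is also written $\chi$. The image of $c$ is the real Frobenius, an involution in $G(\Q)$ which we again call $c$.

\subsection{The torsor of paths}\label{paths}
Take as base points on $\Pro^1\backslash\{0,1,\infty\}$ the tangent vectors $1$ at $0$ and $-1$ at $1$, and let $\dch$ be the straight path between them. Paths are composed from left to right. Let $x$ be the small anticlockwise loop around $0$, and let $y$ be $\dch$, followed by the small clockwise loop around $1$, followed by $\dch^{-1}$. The fundamental group $F$ at $0$ is free on $x,y$. We identify the path $\gamma\,\dch$ with $\gamma\in F$, and embed $F$ in $\Z\ser$ by
$$x=1+X,\qquad y=1+Y.$$
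Thus $\dch$ becomes the series $1$. A \emph{word} is a monomial $w$ in $X,Y$, possibly empty, and $|w|$ is its length. The symbol $O(n)$ stands for terms of degree at least $n$.

The ring of functions on the unipotent torsor of paths is a commutative algebra $\Oo$ in ind-$\MT(\Z)$ \cite[\S\S4--5]{DG}. Its realizations are as follows; see also \cite[\S15]{D89} and \cite{Ihara}.

\smallskip\noindent\emph{Betti.} The space $\Oo_\Be$ has a basis $(a_w)$ indexed by words, where $a_w(S)$ is the coefficient of $w$ in the series $S$.

\smallskip\noindent\emph{De Rham.} The space $\Oo_\dR$ has a basis $(\omega_w)$, with $\omega_w$ of degree $|w|$. The comparison isomorphism sends $\omega_w$ to the regularized iterated integral of $w$, viewed as a function of the path, where $X$ stands for $dt/t$ and $Y$ for $dt/(1-t)$. Since the generating series of iterated integrals is multiplicative in the path, this reads
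\begin{equation}\label{comp}
\sum_w\omega_w(S)\,w=S\big(e^{2\pi iX}-1,\ \Phi e^{2\pi iY}\Phi^{-1}-1\big)\,\Phi,
\end{equation}
where $\Phi=1+\zeta(2)(YX-XY)+O(3)$ is the generating series for $\dch$. In particular,
\begin{equation}\label{lead}
\omega_w\in(2\pi i)^{|w|}a_w+\sum_{|v|<|w|}\C\,a_v.
\end{equation}

\smallskip\noindent\emph{$2$-adic.} Let $\widehat F$ be the pro-$2$ completion of $F$, so that $\Z_2[[\widehat F]]=\Z_2\ser$. The group $\Gamma$ acts on pro-$2$ paths compatibly with composition, and $g\in\Gamma$ raises each of the two small loops to the power $\chi(g)$. Write $g(\dch)=f_g\,\dch$ with $f_g\in\widehat F$. The action on paths from $0$ to $1$ then extends to the continuous linear action on $\Z_2\ser$ given by
\begin{equation}\label{action}
g\cdot S=S\big(x^{\chi(g)}-1,\ f_g\,y^{\chi(g)}f_g^{-1}-1\big)\,f_g.
\end{equation}
The action on $\Oo_\Be\otimes\Q_2$ is the dual one: $(g^{-1}a)(S)=a(g\cdot S)$. Since $\dch$ is a real path, $f_c=1$.

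\subsection{Definition of motivic multiple zeta values}
Write $\ev(a)=a(1)$ for evaluation on $\dch$. It is a ring homomorphism on $\Oo_\Be\otimes\C=\Oo_\dR\otimes\C$.

\begin{defn}[{\cite[\S2.2]{Brown}}]
Let $J$ be the largest graded $U_\dR$-stable ideal of $\Oo_\dR$ killed by $\ev$, and set $\Ho=\Oo_\dR/J=\bigoplus_N\Ho_N$. The element $\zetam(n_1,\ldots,n_r)\in\Ho$ is the class of $\omega_w$ for
\begin{equation}\label{word}
w=YX^{n_1-1}\cdots YX^{n_r-1}.
\end{equation}
\end{defn}

The period map $\Ho\to\R$ is induced by $\ev$, and sends this element to \eqref{mzv} if $n_r\geq2$. We call \eqref{word} a \emph{Hoffman word} if $r\geq0$ and every $n_i$ is $2$ or $3$. The number $d_N$ of Hoffman words of length $N$ satisfies $\sum d_Nz^N=(1-z^2-z^3)^{-1}$.

The graded $U_\dR$-stable subspaces of $\Oo_\dR$ are exactly the realizations of submotives of $\Oo$. If $\ev$ kills such a subspace, it also kills the ideal generated by it, which is again graded and stable. Therefore $J=\Jo_\dR$, where $\Jo$ is the largest submotive of $\Oo$ such that $\ev$ vanishes on $\Jo_\dR\otimes\C=\Jo_\Be\otimes\C$. Set
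$$B=\Oo_\Be/\Jo_\Be.$$
Thus $\Ho$ and $B$ are two realizations of the motive $\Oo/\Jo$. By maximality of $\Jo$, the kernel of $\ev:B\to\Q$ contains no non-zero subrepresentation of $G$. Since $\Jo_\Be\otimes\Q_2$ is stable under $\Gamma$ and vanishes at $1$, we also have
\begin{equation}\label{orbit}
a(t\cdot1)=0\qquad\text{for all }a\in\Jo_\Be,\ t\in\Z[\Gamma].
\end{equation}

\subsection{The upper bound}
The next lemma is the bound of Deligne and Goncharov \cite[\S5]{DG}; see also Terasoma \cite{Ter}. We include a proof.

\begin{lem}\label{upper}
For all $N\geq0$, we have $\dim\Ho_N\leq d_N$.
\end{lem}

\begin{proof}
Put $\iota=\tau(-1)$. The element $c\iota$ lies in $U(\Q)$, so has a unique square root $u$ there. Conjugation by $\iota$ inverts $c\iota$, hence inverts $u$, and so $u\iota u^{-1}=u^2\iota=c$. After conjugating $\tau$ and the $\sigma_i$ by $u$, we may assume that $\tau(-1)=c$. Let $B=\bigoplus_{n\geq0}B_n$ be the resulting grading. Then $\dim B_n=\dim\Ho_n$, and $\ev$ vanishes on $B_n$ for odd $n$ because $c$ fixes $\dch$.

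Consider the following linear forms on $B_N$:
\begin{equation}\label{forms}
b\mapsto\ev(\sigma_{i_1}\cdots\sigma_{i_k}b),\qquad k\geq0,\quad N-i_1-\cdots-i_k\in\{0,2,4,\ldots\}.
\end{equation}
If they all vanish at $b$, then $\ev$ kills every $\sigma_{i_1}\cdots\sigma_{i_k}b$. These vectors span a subrepresentation of $G$, so $b=0$. The forms \eqref{forms} therefore span the dual of $B_N$. There are $d_N$ of them, since
\[
\frac1{1-z^2}\cdot\frac1{1-z^3-z^5-\cdots}=\frac1{1-z^2-z^3}.\qedhere
\]
\end{proof}

\subsection{The role of $\zeta(2)$}
We need $f_g$ only up to degree two, where it is well known (cf.\ \cite{D89,Ihara}). It can be read off from Euler's formula $\zeta(2)=-(2\pi i)^2/24$.

\begin{lem}\label{two}
For every $g\in\Gamma$,
$$f_g=1+\frac{\chi(g)^2-1}{24}\,(XY-YX)+O(3).$$
\end{lem}

\begin{proof}
If $|w|\leq2$, then $U_\dR$ fixes $\omega_w$ for reasons of degree. Hence $\Q\,\omega_w$ is the de Rham realization of a submotive isomorphic to $\Q(-|w|)$. Any $a\in\Oo_\Be\cap\C\,\omega_w$ lies in the Betti realization of this submotive, and so $a(f_g)=(g^{-1}a)(1)=\chi(g)^{|w|}a(1)$. By \eqref{comp},
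$$\omega_X=2\pi i\,a_X,\qquad\omega_Y=2\pi i\,a_Y,\qquad\omega_{YX}=(2\pi i)^2\big(a_{YX}-\tfrac1{24}a_\emptyset\big).$$
It follows that $a_X(f_g)=a_Y(f_g)=0$ and $a_{YX}(f_g)=(1-\chi(g)^2)/24$. The first two equations place $f_g$ in the closed commutator subgroup of $\widehat F$, so its quadratic term is a multiple of $XY-YX$.
\end{proof}

\section{Calculation modulo $2$}\label{sec3}

Fix $s\in\Gamma$ with $\chi(s)=5$, and define $t_2,t_3$ by \eqref{t23}. In the next two lemmas all coefficients are in $\F_2$. Let $\partial$ and $D$ be the derivations of $\F_2\langle X,Y\rangle$ given by
$$\partial X=XX,\quad\partial Y=YY,\qquad DX=0,\quad DY=XYY+YYX,$$
and define linear operators of degrees $2$ and $3$ by
$$E_2P=DP+P\,(XY+YX),\qquad E_3=\partial E_2+E_2\partial.$$

\begin{lem}\label{leading}
Let $S\in\F_2\ser$, and suppose that $S=P+O(m+1)$ with $P$ homogeneous of degree $m$. Then $t_n\cdot S=E_nP+O(m+n+1)$ for $n=2,3$.
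\end{lem}

\begin{proof}
We have $f_c=1$ and $\chi(c)=-1$. Since $x^{-1}-1=X+XX+O(3)$, and likewise for $y$, formula \eqref{action} gives
$$(c-1)\cdot S=\partial P+O(m+2).$$
Next, $f_s=1+XY+YX+O(3)$ by lemma \ref{two}, and $(1+X)^5=1+X+O(4)$. The substitution in \eqref{action} for $g=s$ is therefore
$$X\mapsto X+O(4),\qquad Y\mapsto Y+[XY+YX,Y]+O(4)=Y+DY+O(4).$$
Multiplying on the right by $f_s$, we obtain
$$(s-1)\cdot S=E_2P+O(m+3).$$
Finally, $t_3=(c-1)(s-1)-(s-1)(c-1)$.
\end{proof}

Let $K\subset\F_2\langle X,Y\rangle$ be the span of the words which begin with $X$, end with $Y$, or contain $YY$. None of these is a Hoffman word. Each of the three conditions survives the doubling of a letter, so $\partial K\subseteq K$. Moreover
\begin{equation}\label{Kstable}
K\,YX\subseteq K,\qquad K\,YXX\subseteq K,
\end{equation}
because a word ending in $Y$ acquires a factor $YY$, and the other two conditions persist.

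\begin{lem}\label{append}
For every $P\in\F_2\langle X,Y\rangle$,
$$E_2P\equiv P\,YX\quad\text{and}\quad E_3P\equiv P\,YXX\pmod K.$$
\end{lem}

\begin{proof}
Every word in $DP$ contains $YY$, and every word in $P\,XY$ ends with $Y$. This proves the first congruence. Applying $\partial$ to it gives
\[
\partial E_2P\equiv(\partial P)\,YX+P\,YYX+P\,YXX\equiv E_2\partial P+P\,YXX\pmod K,
\]
which is the second.
\end{proof}

\begin{defn}
For the Hoffman word $u=YX^{n_1-1}\cdots YX^{n_r-1}$, let
$$S_u=t_{n_r}\cdots t_{n_1}\cdot1\ \in\ \Z_2\ser.$$
\end{defn}

\begin{cor}\label{triangular}
Let $u,v$ be Hoffman words with $|v|\leq|u|$. Then $a_v(S_u)\in\Z_2$ is odd if $v=u$, and even otherwise.
\end{cor}

\begin{proof}
By lemma \ref{leading}, the reduction of $S_u$ modulo $2$ is $E_{n_r}\cdots E_{n_1}(1)+O(|u|+1)$. By lemma \ref{append}, \eqref{Kstable} and induction on $r$, we have $E_{n_r}\cdots E_{n_1}(1)\in u+K$.
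\end{proof}

\section{Proof of the main theorem}\label{sec4}

\begin{proof}[Proof of theorem \ref{main}]
Fix $N\geq0$, and let $u,v$ range over the Hoffman words of length at most $N$, ordered by length. By corollary \ref{triangular}, the matrix
$$A=\big(a_v(S_u)\big)_{u,v}$$
is unitriangular modulo $2$. It is therefore invertible over $\Z_2$.

Let $W_N\subseteq B$ be spanned by the classes of all $a_w$ with $|w|\leq N$, and set $W_{-1}=0$. By \eqref{lead}, the comparison isomorphism identifies
\begin{equation}\label{WN}
W_N\otimes\C=(\Ho_0\oplus\cdots\oplus\Ho_N)\otimes\C.
\end{equation}
By \eqref{orbit}, evaluation at $S_u$ is a well-defined $\Q$-linear map $B\to\Q_2$. Since $A$ is invertible, the classes of the $a_v$ are linearly independent in $W_N$. There are $d_0+\cdots+d_N$ of them. By \eqref{WN} and lemma \ref{upper}, they form a basis of $W_N$, and $\dim\Ho_N=d_N$.

Now let $w$ be any word of length $N$, and write
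\begin{equation}\label{expand}
a_w=\sum_{|v|\leq N}\lambda_v\,a_v\quad\text{in }B,\qquad\lambda_v\in\Q.
\end{equation}
By \eqref{lead}, the class of $\omega_w-\sum_{|v|=N}\lambda_v\omega_v$ lies in $W_{N-1}\otimes\C$. It also lies in $\Ho_N$, so it vanishes by \eqref{WN} for $N-1$. Hence
\begin{equation}\label{result}
\omega_w=\sum_{|v|=N}\lambda_v\,\omega_v\quad\text{in }\Ho.
\end{equation}
The $d_N$ elements \eqref{basis} of weight $N$ thus span $\Ho_N$, and so form a basis.

Finally, evaluating \eqref{expand} at every $S_u$ shows that $A$ sends the vector $(\lambda_v)$ to the vector $(a_w(S_u))$, whose entries are in $\Z_2$. Therefore $\lambda_v\in\Z_2\cap\Q$.
\end{proof}

\begin{proof}[Proof of corollary \ref{maincor}]
The first statement is the image of \eqref{result} under the period map. For the second, note that $\Oo$ contains a copy of $\Q(-1)$. The kernel of the action of $G$ on $\Oo_\Be$ is therefore contained in $U$, and being normal in $G$, it has a graded Lie algebra. An element of this Lie algebra which lowers degrees by $N$ is a linear combination of products $\sigma_{i_1}\cdots\sigma_{i_k}$ with $i_1+\cdots+i_k=N$, and it kills $B_N$. Since $\dim B_N=d_N$, the forms \eqref{forms} are linearly independent, so every coefficient of the combination is zero. The kernel is thus trivial.
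\end{proof}

\section{Remarks}

The proof determines the coordinates in \eqref{result} modulo $2$. If $u$ is a Hoffman word of length $N$, evaluating \eqref{expand} at $S_u$ gives $\lambda_u\equiv a_w(S_u)$, which is the coefficient of $w$ in $E_{n_r}\cdots E_{n_1}(1)$. For example,
$$E_2E_2(1)=XXYY+YYXX+XYXY+XYYX+YXXY+YXYX$$
contains $YYXX$ and does not contain $YXXX$. This agrees with the classical values $\zeta(1,3)=\frac13\zeta(2,2)$ and $\zeta(4)=\frac43\zeta(2,2)$.

The following motivates the choice of $c$ and $s$, and plays no part in the proof. The Galois group of the maximal pro-$2$ extension of $\Q$ unramified outside $2$ and $\infty$ is the free pro-$2$ product of $\Z/2\Z$ and $\Z_2$ \cite{Marks}, and is generated by the images of $c$ and $s$. Modulo $2$, the operator $c-1$ has square zero and kills $\dch$. The monomials in $c-1$ and $s-1$ which can act non-trivially on $\dch$ are thus the words in $s-1$ and $(c-1)(s-1)$. These raise degrees by $2$ and $3$, which accounts for the series $(1-z^2-z^3)^{-1}$.

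Through lemma \ref{upper}, our argument depends on Borel's computation of the rational $K$-theory of $\Z$, as Brown's does. If one only wants the spanning statement for real numbers, the method of \cite{Hirose,Seki1} avoids motives altogether and produces explicit relations. Our method also gives no upper bound for $\mathfrak{grt}_1$, and so does not reprove the Deligne--Drinfeld conjecture.

\end{document}
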